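# Unique products and diffuse groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kionke and Raimbault asked whether a group can have unique products without being diffuse, and noted that the question is open even for crystallographic, amenable, linear or hyperbolic groups. We answer it in general and in each of these four classes. We give an explicit hyperbolic group, linear over $\mathbb Z$, that has unique products and is not diffuse. We also prove that every amenable group with unique products is diffuse, and hence left-orderable and locally indicable.

## 1. Introduction

A group $G$ has *unique products* if, for all finite nonempty $A,B\subseteq G$, some element has exactly one expression $ab$ with $a\in A$ and $b\in B$. The group algebra of such a group over any field has no zero divisors and only trivial units (see [7, §2.4]).

A *ravel* is a finite nonempty set $R\subseteq G$ in which every element is the middle term of a three-term progression: for each $r\in R$ there is $s\ne1$ with $rs,rs^{-1}\in R$. A group is *diffuse* if it contains no ravel. Bowditch [2] introduced this property, and we use the formulation of [10, 11]. The standard implications are

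$$\text{locally indicable}\ \Rightarrow\ \text{left-orderable}\ \Rightarrow\ \text{diffuse}\ \Rightarrow\ \text{unique products}.\tag{1}$$

### Previous results

The first two implications are strict, by examples of Bergman and of Dunfield (see [10]). For amenable groups both can be reversed, by theorems of Morris [12] and of Linnell and Witte Morris [11].

About the third implication, Kionke and Raimbault [10, Question 1] asked:

> Does there exist a group which is not diffuse but has unique products?

They pointed out that the answer was unknown even for crystallographic, amenable, linear or hyperbolic groups. The problem is still recorded as open in 2026 by Dietrich, Lee, Nies and Vinyals [7, §2.4].

Torsion-free groups without unique products have been obtained by small cancellation [15, 17], by computer searches [14, 13, 7], and by Carter's construction in amalgams of Klein bottle groups [4]. Promislow's example [14] is the group in which Gardam [8] disproved the unit conjecture. These results do not characterize unique products even among virtually abelian groups.

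### New results

**Theorem A.** *The group*

$$G=\bigl\langle\, a_n,b_n\ (n\in\mathbb Z/13)\ \bigm|\ a_0=1,\quad a_nb_n^{-1}a_n=b_{n+1},\quad b_na_{n-3}^{-1}b_n=a_{n-9}\,\bigr\rangle$$

*has unique products and is not diffuse. It is torsion-free, hyperbolic, virtually special, and linear over $\mathbb Z$.*

This is one member of the family in Theorem 3.1.

**Theorem B.** *Every amenable group with unique products is diffuse. Hence the four properties in (1) are equivalent for amenable groups.*

So the answer to the question is yes for hyperbolic and for linear groups, and no for amenable and for crystallographic groups.

**Corollary C.**

1. *No nontrivial finitely generated amenable group with finite abelianization has unique products.*
2. *A virtually polycyclic group has unique products if and only if it is poly-$\mathbb Z$.*
3. *Let $H$ be a finite group. All Bieberbach groups with holonomy $H$ have unique products if and only if every Sylow subgroup of $H$ is cyclic. None of them has unique products if and only if $H$ is not solvable.*

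*Proof.* The groups in part 1 are not locally indicable, so Theorem B applies. Parts 2 and 3, with "diffuse" in place of "unique products", are proved in [10, §3]. Theorem B transfers them. ∎

For example, for every prime $p$ there is a Bieberbach group with holonomy $(\mathbb Z/p)^2$ that does not have unique products.

### Origin of the method

Our starting point is Carter's idea [4] of building sets without unique products from overlapping progressions, so that only the ends of the progressions remain to be matched. Carter matches the ends using Klein bottle relations.

For Theorem B we overlap two-term progressions in all the directions that occur in a ravel, and replace the matching of ends by a Følner count. One step is the familiar passage from large average degree to a subgraph of large minimum degree.

For Theorem A we impose only the relations saying that certain three-term progressions overlap. We show that if the overlap pattern has girth at least six, then products can never all be matched. Like Delzant [6] and Bowditch [2], we consider pairs of points at maximal distance. Here maximality alone does not give uniqueness, and the work lies in choosing among the maximal pairs.

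## 2. Amenable groups

We use Følner's criterion in the following form. If $G$ is amenable, $K\subseteq G$ is finite and $\varepsilon>0$, then there is a finite nonempty $F\subseteq G$ with $|FK|<(1+\varepsilon)|F|$.

**Proposition 2.1.** *Let $G$ be an amenable group containing a ravel $R$ with $m$ elements. There is a finite nonempty $B\subseteq G$ with the following property. Every finite nonempty $F\subseteq G$ satisfying*

$$|F(B\cup R)|<\Bigl(1+\frac1{m2^m}\Bigr)|F|\tag{2}$$

*has a nonempty subset $A$ such that $AB$ has no uniquely represented element.*

*Proof.* Write $R=\{r_1,\dots,r_m\}$, and choose $s_i\neq1$ with $r_is_i^{\pm1}\in R$. Put $N=2^m-1$. For a finite set $E\subseteq G$ and $x\in E$, define

$$e(E)=\sum_{i=1}^m2^{i-1}\,\bigl|\{y\in E:ys_i\in E\}\bigr|,\qquad
\deg_E(x)=\sum_{i=1}^m2^{i-1}\bigl(\mathbf 1_E(xs_i)+\mathbf 1_E(xs_i^{-1})\bigr).$$

Then $0\le e(E)\le N|E|$ and $e(E)-e(E\setminus\{x\})=\deg_E(x)$. The weights are chosen so that

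$$\deg_E(x)=N\ \Longrightarrow\ \mathbf 1_E(xs_i)+\mathbf 1_E(xs_i^{-1})=1\ \text{ for every }i.\tag{3}$$

Indeed, $\deg_E(x)-N=\sum_i2^{i-1}c_i$, where $c_i=\mathbf 1_E(xs_i)+\mathbf 1_E(xs_i^{-1})-1\in\{-1,0,1\}$. If $i$ is the least index with $c_i\ne0$, this sum is nonzero modulo $2^i$.

*Choice of $B$.* Følner's criterion for $K=\{1,s_1,\dots,s_m\}$ and $\varepsilon=1/N$ gives a finite set $E$ with $e(E)>(N-1)|E|$. Let $B$ be an inclusion-minimal set satisfying this inequality. Then $B$ is nonempty, and $e(B\setminus\{x\})\le(N-1)(|B|-1)$ for every $x\in B$. Since degrees are integers,

$$\deg_B(x)\ge N\qquad\text{for all }x\in B.\tag{4}$$

*Removing unique products.* Let $F$ satisfy (2). Suppose, for a contradiction, that $AB$ has a uniquely represented element for every nonempty $A\subseteq F$. Put $n=|F|$ and $\Delta=|F(B\cup R)|-n$.

Start with $F_1=F$. For $l=1,\dots,n$, choose a uniquely represented element $x_l=g_lb_l$ of $F_lB$, and put $F_{l+1}=F_l\setminus\{g_l\}$. Uniqueness gives $x_l\notin F_{l+1}B$. Hence the $x_l$ are distinct, and

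$$g_lB\subseteq F_lB\subseteq E_l:=FB\setminus\{x_1,\dots,x_{l-1}\}.$$

By (4), $\deg_{E_l}(x_l)\ge\deg_{g_lB}(x_l)=\deg_B(b_l)\ge N$. On the other hand, telescoping gives

$$\sum_{l=1}^n\deg_{E_l}(x_l)\le e(FB)\le N(n+\Delta).$$

So the set $T=\{x_l:\deg_{E_l}(x_l)=N\}$ has at least $n-N\Delta$ elements. Since $T\subseteq FB$,

$$|F(B\cup R)\setminus T|\le(N+1)\Delta=2^m\Delta.\tag{5}$$

*No translate $gR$ is contained in $T$.* Otherwise, let $l$ be least with $x_l\in gR$, and write $x_l=gr_i$. Then $gR\subseteq E_l$, so both $x_ls_i$ and $x_ls_i^{-1}$ lie in $E_l$. This contradicts (3).

Thus for each $g\in F$ there is $r\in R$ with $gr\in F(B\cup R)\setminus T$. Each element of this last set arises from at most $m$ elements $g$. By (5), $n\le m2^m\Delta$, which contradicts (2). ∎

*Proof of Theorem B.* Sets $F$ satisfying (2) exist by amenability. So an amenable group with a ravel does not have unique products. The second assertion follows from the theorem of Linnell and Witte Morris [11] that every diffuse amenable group is locally indicable. ∎

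## 3. The examples

Let $\Gamma$ be a finite nonempty simple graph of girth at least $6$, with its edges oriented so that each vertex has exactly two outgoing edges. Adjacency, walks and girth always refer to the underlying undirected graph.

Define a square complex $Y$ as follows. It has two vertices $v_0,v_1$, and one edge $r_i$ from $v_0$ to $v_1$ for each vertex $i$ of $\Gamma$. For each $i$, with out-neighbours $j$ and $k$, attach one square along

$$r_i\,r_j^{-1}\,r_i\,r_k^{-1}.$$

Put $G_\Gamma=\pi_1(Y)$. Collapsing one edge $r_{i_0}$ gives a presentation with generators $r_i$, the relation $r_{i_0}=1$, and one relation $r_ir_j^{-1}r_i=r_k$ for each $i$.

**Theorem 3.1.** *The group $G_\Gamma$ has unique products and is not diffuse. It is torsion-free, hyperbolic, virtually special, and linear over $\mathbb Z$.*

To obtain Theorem A, take the graph with vertices $a_n,b_n$ for $n\in\mathbb Z/13$ and edges

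$$a_n\to b_n,\qquad a_n\to b_{n+1},\qquad b_n\to a_{n-3},\qquad b_n\to a_{n-9}.$$

It is bipartite, and $a_n$ is adjacent to $b_m$ exactly when $m-n\in\{0,1,3,9\}$. The twelve differences of distinct elements of this set are distinct modulo $13$, so there are no $4$-cycles. The girth is therefore at least $6$.

*Proof of Theorem 3.1, except for unique products.* At each of $v_0$ and $v_1$, the square belonging to $i$ contributes the link edges $\{i,j\}$ and $\{i,k\}$. So both vertex links are copies of $\Gamma$. By the link condition [3, Chapter II.5], the universal cover $X$ of $Y$ is a CAT(0) square complex. If each square is instead made a regular hyperbolic quadrilateral with angles $\pi/3$, the same condition shows that $X$ is CAT($-1$). Hence $G_\Gamma$ is torsion-free and hyperbolic.

A hyperbolic group acting properly and cocompactly on a CAT(0) cube complex is virtually compact special [1], and virtually compact special groups are linear over $\mathbb Z$ [9].

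The elements $r_i\in G_\Gamma$ are distinct, because $X$ has no multiple edges. If $j,k$ are the out-neighbours of $i$, then $s=r_i^{-1}r_k=r_j^{-1}r_i$ is nontrivial and satisfies $r_is=r_k$ and $r_is^{-1}=r_j$. So the $r_i$ form a ravel. ∎

The rest of the paper proves that $G_\Gamma$ has unique products.

## 4. Geometry of the universal cover

Give the label $i$ to each lift of $r_i$. The group $G_\Gamma$ acts freely on the vertices of $X$ and preserves labels. By construction:

- At each vertex there is exactly one edge with each label.
- Two edges at a vertex span a square exactly when their labels are adjacent in $\Gamma$.
- The labels around a square are $i,j,i,k$, where $j,k$ are the out-neighbours of $i$.

For labels, write $\alpha\sim\beta$ if they are adjacent, and $\alpha\simeq\beta$ if they are adjacent or equal. The girth hypothesis gives:

**(G)** *Two distinct neighbours of a vertex $\nu$ of $\Gamma$ cannot be joined by a walk of length at most $3$ that avoids $\nu$.*

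Let $d$ be the path metric on the $1$-skeleton of $X$. We use the following standard facts about CAT(0) cube complexes [5, 16].

- The distance between two vertices is the number of hyperplanes separating them. A geodesic crosses each of these hyperplanes once, and crosses no others.
- Any three vertices have a *median*, the vertex lying on the majority side of every hyperplane.
- Every embedded $4$-cycle bounds a square.
- Every vertex $z$ has a *gate* on each square $S$. This is the corner $\pi(z)$ such that $d(z,c)=d(z,\pi(z))+d(\pi(z),c)$ for all corners $c$. We write $d(z,S)=d(z,\pi(z))$.

To *base at* a vertex $x$ means to identify each vertex with the set of hyperplanes separating it from $x$. Distance is then the size of the symmetric difference. If $u,v$ are vertices, so is $u\cap v$, the median of $u,v,x$. If both are contained in a vertex $w$, then $u\cup v$ is also a vertex, the median of $u,v,w$.

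An edge $vw$ at $v$ *leads toward* $x$ if $d(w,x)<d(v,x)$. Let $L(v,x)$ be the set of labels of these edges. Define the interval and its levels by

$$I(x,y)=\{v:d(x,v)+d(v,y)=d(x,y)\},\qquad I_t(x,y)=\{v\in I(x,y):d(x,v)=t\}.$$

**Lemma 4.1.**

(a) *Two distinct edges at $v$ leading toward $x$ span a square whose fourth corner has distance $d(v,x)-2$ from $x$. In particular, $\alpha\simeq\beta$ for all $\alpha,\beta\in L(v,x)$, and $|L(v,x)|\le2$.*

(b) *We have $v\in I(x,y)$ if and only if $L(v,x)\cap L(v,y)=\emptyset$.*

*Proof.* (a) Base at $x$. The other ends of the edges are $v\setminus\{h\}$ and $v\setminus\{h'\}$ with $h\ne h'$. Their intersection is the fourth corner. The bound on $|L(v,x)|$ holds because $\Gamma$ has no triangles.

(b) An edge at $v$ leading toward both $x$ and $y$ shows that $v\notin I(x,y)$. Conversely, if $v\notin I(x,y)$, then $v$ differs from the median of $v,x,y$. The first edge of a geodesic from $v$ to this median leads toward both $x$ and $y$. ∎

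The next lemma is the usual description of four points in a median graph. Given vertices $x,y,x',y'$, let $H_1,H_2,H_3$ be the sets of hyperplanes inducing the partitions

$$xx'\,|\,yy',\qquad xy\,|\,x'y',\qquad xy'\,|\,x'y,$$

respectively, and put $n_l=|H_l|$. For each of the four points $z$, let $\delta_z$ be the number of hyperplanes separating it from the other three.

**Lemma 4.2.** *There is an isometric embedding $\varphi$ of the integer box $[0,n_1]\times[0,n_2]\times[0,n_3]$, with its $\ell^1$ metric, into the vertex set of $X$ such that*

$$d(z,\varphi(c))=\delta_z+\|c-c_z\|_1\qquad(z=x,y,x',y'),$$

*where*

$$c_x=(0,0,0),\quad c_y=(n_1,0,n_3),\quad c_{x'}=(0,n_2,n_3),\quad c_{y'}=(n_1,n_2,0).$$

*At least one $n_l$ is zero, and at most one $n_l$ exceeds $1$.*

*Proof.* Base at $x$, and let $H_0=y\cap x'\cap y'$. This is a vertex. So are

$$H_0\cup H_1=y\cap y',\qquad H_0\cup H_2=x'\cap y',\qquad H_0\cup H_3=x'\cap y,$$

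and the median $H_0\cup H_1\cup H_2\cup H_3$ of $y,x',y'$.

For each $l$, choose a geodesic $u_l(0),\dots,u_l(n_l)$ from $H_0$ to $H_0\cup H_l$. It adds the elements of $H_l$ one at a time. Put $\varphi(c)=u_1(c_1)\cup u_2(c_2)\cup u_3(c_3)$. This is a vertex, since all three sets are contained in the median above. The distance formulas follow by taking symmetric differences.

If all $n_l$ were positive, a corner of the box would give a triangle in a vertex link. If two of them exceeded $1$, a $2\times2$ grid would give a $4$-cycle in a link. ∎

**Lemma 4.3.** *Each level $I_t(x,y)$ has at most two vertices. If it has two, they are opposite corners of a square whose other corners lie in $I_{t-1}(x,y)$ and $I_{t+1}(x,y)$.*

*Proof.* Base at $x$. The vertices in $I_t(x,y)$ are $t$-element subsets of $y$. For two distinct such vertices $u,v$, apply Lemma 4.2 with $x'=u$ and $y'=v$. Then $n_1=|v\setminus u|=|u\setminus v|=n_3$, so this number is $1$. The required square has corners $u\cap v$, $u$, $u\cup v$, $v$.

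Three $t$-element sets that pairwise differ by one exchange have either an intersection of size $t-1$ or a union of size $t+1$. Three vertices in one level would therefore give a vertex with three edges leading toward $y$, or three leading toward $x$. This contradicts Lemma 4.1(a). ∎

The next lemma is the main use of the labelling $i,j,i,k$.

**Lemma 4.4 (exchange).** *Let $s\in G_\Gamma\setminus\{1\}$, $x'=sx$ and $y'=sy$. Suppose that $I_t(x,y)\cap I_t(x',y')\ne\emptyset$ for some $t$. Then one of the pairs $(z,w)=(x',y)$ and $(z,w)=(x,y')$ satisfies*

$$d(z,w)=d(x,y)\qquad\text{and}\qquad|I(z,w)|<|I(x,y)|.$$

*Proof.* Let $v$ lie in the intersection. Then $v$ and $s^{-1}v$ are distinct vertices of $I_t(x,y)$, so they are opposite corners of a square as in Lemma 4.3. Name its labels so that the sides at $v$ are labelled $i,j$ and the sides at $s^{-1}v$ are labelled $i,k$.

Interchanging $x$ and $y$ if necessary, assume that the $i$-side at $v$ leads toward $x$. Then the $j$-side at $v$ leads toward $y$. At $s^{-1}v$, the $k$-side leads toward $x$ and the $i$-side leads toward $y$. Translating the last two statements by $s$, we obtain

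$$i\in L(v,x),\qquad j\in L(v,y),\qquad k\in L(v,x'),\qquad i\in L(v,y').$$

By Lemma 4.1(b), $i$ lies in neither $L(v,y)$ nor $L(v,x')$.

Suppose that $\alpha\in L(v,y)$ and $\beta\in L(v,x')$ satisfy $\alpha\simeq\beta$. By Lemma 4.1(a), $j\simeq\alpha\simeq\beta\simeq k$. This walk avoids $i$, contrary to (G). So no label in $L(v,y)$ is equal or adjacent to a label in $L(v,x')$.

Lemma 4.1(b) now gives $v\in I(x',y)$. Thus $d(x',y)=t+d(v,y)=d(x,y)$. Also $I_t(x',y)=\{v\}$, since otherwise the square from Lemma 4.3 would give adjacent labels in $L(v,x')$ and $L(v,y)$.

Every geodesic from $x'$ to $y$ therefore passes through $v$. It follows that

$$I_l(x',y)\subseteq I_l(x',y')=sI_l(x,y)\quad(l<t),\qquad I_l(x',y)\subseteq I_l(x,y)\quad(l>t).$$

Since $|I_t(x',y)|=1$ and $|I_t(x,y)|=2$, summing over the levels proves the lemma. ∎

**Lemma 4.5 (crossing).** *Suppose that $d(x,y)=d(x',y')=D$, that $d(x,y')\le D$ and $d(x',y)\le D$, and that $d(x,x')$ is even. Then for some $t$ one of the following holds.*

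(a) *$I_t(x,y)\cap I_t(x',y')\neq\emptyset$.*

(b) *There is a square whose corners $p,q,p',q'$, in cyclic order, are the gates of $x,y,x',y'$ respectively, and*

$$d(x,p)=d(x',p')=t,\qquad d(y,q)=d(y',q')=D-t-1.$$

*Proof.* Use the notation of Lemma 4.2. Counting hyperplanes gives

$$\begin{aligned}
d(x,y)&=\delta_x+\delta_y+n_1+n_3,& d(x',y')&=\delta_{x'}+\delta_{y'}+n_1+n_3,\\
d(x',y)&=\delta_{x'}+\delta_y+n_1+n_2,& d(x,y')&=\delta_x+\delta_{y'}+n_1+n_2,
\end{aligned}$$

and $d(x,x')=\delta_x+\delta_{x'}+n_2+n_3$. The hypotheses give $|\delta_{x'}-\delta_x|\le n_3-n_2$. Since $d(x,x')$ is even,

$$h=\tfrac12\,(n_3-n_2+\delta_{x'}-\delta_x)$$

is an integer with $0\le h\le n_3-n_2$. Put $t=\delta_x+h=\delta_{x'}+n_3-n_2-h$.

If $n_2=0$, the distance formulas of Lemma 4.2 show that $\varphi(0,0,h)$ lies in both $I_t(x,y)$ and $I_t(x',y')$.

If $n_2>0$, then $n_3\ge n_2$ and Lemma 4.2 force $n_1=0$ and $n_2=1$. The same formulas then give (b), with

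$$p=\varphi(0,0,h),\quad q=\varphi(0,0,h+1),\quad p'=\varphi(0,1,h+1),\quad q'=\varphi(0,1,h).\qquad∎$$

**Lemma 4.6 (shortcut).** *Let $pq$ be a side of a square $S$, and let $x,y$ have gates $p,q$ on $S$. Suppose that $d(x,y)<d(x,p)+1+d(q,y)$. Then $L(p,x)$ contains a label adjacent to the label of $pq$. This label differs from the labels of both sides of $S$ at $p$.*

*Proof.* Since $d(x,q)=d(x,p)+1$, we have $q\notin I(x,y)$. By Lemma 4.1(b), some edge $f$ at $q$ leads toward both $x$ and $y$. It is not $qp$, because $q$ is the gate of $y$.

The edges $f$ and $qp$ both lead toward $x$, so they span a square as in Lemma 4.1(a). The side opposite $f$ is an edge at $p$ leading toward $x$, and its label is adjacent to that of $pq$. The last assertion holds because $p$ is the gate of $x$. ∎

## 5. Proof of unique products

Suppose that $A,B\subseteq G_\Gamma$ are finite and nonempty and that $AB$ has no uniquely represented element. Fix a vertex $o$ of $X$, and put

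$$U=A^{-1}o,\qquad V=Bo,\qquad D=\max\{d(z,w):z\in U,\ w\in V\}.$$

All points of $U\cup V$ lie over the same vertex of $Y$, so their mutual distances are even. Call $(z,w)\in U\times V$ *long* if $d(z,w)=D$.

Every long pair $(z,w)$ has a *partner*, meaning a long pair $(sz,sw)$ with $s\ne1$. Indeed, write $(z,w)=(a^{-1}o,bo)$ and take a second representation $ab=a'b'$. Then $s=a'^{-1}a\neq1$ satisfies $sz=a'^{-1}o$ and $sw=b'o$.

### Step 1. A central square

Choose a long pair $(x,y)$ with $|I(x,y)|$ minimal, and a partner $(x',y')=(sx,sy)$. Lemma 4.5 applies to these points. Alternative (a) is excluded by Lemma 4.4 and minimality. We obtain a square $S$ with corners $p,q,p',q'$ and an integer $t$ as in alternative (b).

From now on, $\pi$ denotes the gate on $S$. Put

$$t'=D-t-1,\qquad P=\{p,p'\},\qquad Q=\{q,q'\}.$$

Let $i$ be the repeated label of $S$, and let $j,k$ be its other labels.

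Each side $e$ of $S$ has one end in $P$ and one in $Q$. Let $M_e$ be the set of long pairs $(z,w)$ such that $\pi(z)$ is the end of $e$ in $P$ and $\pi(w)$ is the end of $e$ in $Q$. We shall find a side $e$ for which $M_e$ is nonempty and closed under taking partners.

### Step 2. Every long pair passes through the square

We claim that for all $z\in U$ and $w\in V$,

$$d(z,S)\le\begin{cases}t&\text{if }\pi(z)\in P,\\ t-1&\text{if }\pi(z)\in Q,\end{cases}
\qquad
d(w,S)\le\begin{cases}t'&\text{if }\pi(w)\in Q,\\ t'-1&\text{if }\pi(w)\in P.\end{cases}\tag{6}$$

We may exchange primed and unprimed letters, and we may exchange the roles of $U$ and $V$. So it suffices to treat $z\in U$ with $\pi(z)\in\{p,q\}$.

Suppose that $\pi(z)=q$. Both sides of $S$ at $q'$ lead toward $z$, and by Lemma 4.1(a) no other edge at $q'$ does. Neither side leads toward $y'$. Hence $q'\in I(z,y')$, and

$$D\ge d(z,y')=d(z,S)+2+t'.$$

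Thus $d(z,S)\le t-1$.

Suppose that $\pi(z)=p$ and $d(z,S)>t$. Then both $d(z,y)$ and $d(z,y')$ are less than $d(z,p)+1+t'$. Let $\lambda,\mu$ be the labels of $pq,pq'$. Lemma 4.6 gives $\alpha,\beta\in L(p,z)\setminus\{\lambda,\mu\}$ with $\alpha\sim\lambda$ and $\beta\sim\mu$. The walk $\alpha\simeq\beta\sim\mu$ joins two distinct neighbours of $\lambda$ and avoids $\lambda$, contrary to (G). This proves (6).

For a long pair $(z,w)$, let $N(z,w)$ be the set of edges joining $I_t(z,w)$ to $I_{t+1}(z,w)$. We have

$$t+1+t'=D\le d(z,S)+d(\pi(z),\pi(w))+d(w,S).$$

By (6), the right side is at most $D$. Equality forces both bounds in (6) to be attained, and leaves only the following possibilities.

- $\pi(z)\in P$ and $\pi(w)\in Q$. Then $(z,w)\in M_e$ for the side $e$ joining these corners. Moreover $\pi(z)\in I_t(z,w)$ and $e\in N(z,w)$.
- The gates are the two corners in $P$. Then $N(z,w)$ contains both sides of $S$ at $\pi(z)$.
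- The gates are the two corners in $Q$. Then $N(z,w)$ contains both sides of $S$ at $\pi(w)$.

In the last two cases, $N(z,w)$ contains an edge labelled $i$.

### Step 3. The set $M_e$ is nonempty for a side labelled $j$ or $k$

We have $(x,y)\in M_{pq}$, so we may assume that $pq$ and $p'q'$ are labelled $i$. Name the other labels so that $pq'$ has label $j$ and $p'q$ has label $k$. It suffices to show that $(x,y')$ or $(x',y)$ is long.

Suppose neither is. Lemma 4.6 gives labels

$$\alpha\in L(p,x),\qquad\beta\in L(p',x'),\qquad\text{with }\alpha\sim j,\quad\beta\sim k,\quad\alpha,\beta\ne i.$$

Both $p$ and $s^{-1}p'$ lie in $I_t(x,y)$.

If $s^{-1}p'=p$, then $\beta\in L(p,x)$. The walk $j\sim\alpha\simeq\beta\sim k$ avoids $i$, contrary to (G).

If $s^{-1}p'\ne p$, then Lemma 4.3 gives adjacent labels $\lambda\in L(p,x)$ and $\mu\in L(p,y)$. Since $i\in L(p,y)$, we obtain a walk

$$\alpha\simeq\lambda\sim\mu\simeq i$$

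inside $L(p,x)\cup L(p,y)$. The gates of $x,y$ are $p,q$, so the edge $pq'$ at $p$ leads toward neither $x$ nor $y$. Hence the walk avoids $j$. It joins the distinct neighbours $\alpha$ and $i$ of $j$, again contrary to (G).

We can therefore fix a side $e$ with $M_e\ne\emptyset$ whose label is not $i$. Renaming if necessary, assume that its label is $j$.

### Step 4. The set $M_e$ is closed under taking partners

By Step 2, if $(z,w)$ is a long pair outside $M_e$, then $N(z,w)$ contains an edge labelled $i$ or $k$. The group action preserves labels, so a pair and its partner have the same labels in their sets $N$. It therefore suffices to prove:

*If $(z,w)\in M_e$, then $N(z,w)$ has no edge labelled $i$ or $k$.*

Recall that $e\in N(z,w)$. By Lemma 4.1(a), two distinct edges of $N(z,w)$ with a common vertex have adjacent labels. Since $j\not\sim k$, no edge of $N(z,w)$ meeting $e$ is labelled $k$.

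No edge of $N(z,w)$ meeting $e$ is labelled $i$ either. The edges labelled $i$ at the ends of $e$ are sides of $S$. Their other ends $c$ satisfy $d(z,c)+d(c,w)=t+t'+3>D$, so they are not in $I(z,w)$.

Finally, suppose that $f\in N(z,w)$ is disjoint from $e$ and has label $\nu\in\{i,k\}$. By Lemma 4.3, the levels $I_t(z,w)$ and $I_{t+1}(z,w)$ consist of the ends of $e$ and $f$, and the two vertices of the first level have a common neighbour in the second. So a third edge of $N(z,w)$ meets both $e$ and $f$. Its label $\mu$ satisfies $j\sim\mu\sim\nu$, and $\mu\ne i$ by the preceding paragraph. If $\nu=i$, then $i,j,\mu$ is a triangle in $\Gamma$. If $\nu=k$, then $i,j,\mu,k$ is a $4$-cycle. Both are impossible.

### Step 5. The contradiction

Choose $(z,w)\in M_e$ with $|I(z,w)|$ minimal within $M_e$, and let $(z',w')$ be a partner. By Step 4, $(z',w')\in M_e$. By Step 2, the end of $e$ in $P$ lies in both $I_t(z,w)$ and $I_t(z',w')$.

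Lemma 4.4 now shows that one of $(z',w)$ and $(z,w')$ is long and has a smaller interval than $(z,w)$. Its gates on $S$ are the same as those of $(z,w)$, so it belongs to $M_e$. This contradicts minimality.

Thus $G_\Gamma$ has unique products. This completes the proofs of Theorem 3.1 and Theorem A. ∎
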